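\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}
\title{Online construction of suffix trees\\ in linear time and compact space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the suffix tree of a string of length $n$ over an alphabet of
size $\sigma\le n$ can be built online, one letter at a time, in $O(n)$
expected total time and $O(n\log\sigma)$ bits of space. After every letter
the algorithm reports the length of the longest repeat that this letter
completes, and the tree can be navigated and searched. Linear time within
this space was known only offline. The fastest online algorithm reporting
these lengths in this space took $O(n\log^2n)$ time. As a consequence, the
Lempel-Ziv parsing can also be computed online in linear expected time and
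$O(n\log\sigma)$ bits.
\end{abstract}

\section{Introduction}
The classical suffix tree algorithms of Weiner~\cite{We73} and
Ukkonen~\cite{Uk95} run in linear time (with hashing, if the alphabet is
large). They are also online: each letter is processed before the next one
is seen. Their drawback is space. They use $\Theta(n\log n)$ bits, while the
text needs only $n\log\sigma$.\footnote{Logarithms are binary unless a base
is shown.}

Compressed suffix trees~\cite{Sa07} fit in $O(n\log\sigma)$ bits, a bound we
call compact. Belazzougui~\cite{Be14} proved that they can be built in
compact space and randomized linear time. Munro, Navarro and
Nekrich~\cite{MNN17} removed the randomization, and Kempa and
Kociumaka~\cite{KK23} reached $O(n\min(1,\log\sigma/\sqrt{\log n}))$ time.
All three constructions need the whole text in advance.

Online algorithms in small space have remained much slower. Their basic task
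is to report, after each letter, the length of the longest repeating suffix
of the text read so far. This is the string depth at which the new leaf
enters the suffix tree of the reversed text. Okanohara and
Sadakane~\cite{OS08} computed it in compact space and $O(\log^3n)$ amortized
time per letter. Prezza and Rosone~\cite{PR20} lowered the time to
$O(\log^2n)$, which is also the cost per letter of the dynamic compressed
suffix tree of Chan et al.~\cite{CHLS07} for constant alphabets. Recently,
Bonizzoni et al.~\cite{BGKK26} obtained $O(\log^2n/\log\log n)$ worst-case
time in $O(n+r\log n)$ bits, where $r$ counts the runs in the Burrows-Wheeler
transform. They also obtained $O((\log n/\log\log n)^2)$ time in
$O(n\log\log n+r\log n)$ bits. The near-real-time algorithms
of~\cite{BI13,KoKu26} use $\Theta(n\log n)$ bits.

The small-space algorithms meet two obstacles. First, they navigate by rank
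queries on a changing sequence, and dynamic rank costs
$\Omega(\log n/\log\log n)$ time per operation~\cite{FS89}. Second, they
have no room for string depths, and must recompute them from samples.

The main result of this paper removes both obstacles. For every alphabet
size, the suffix tree can be built online in $O(n)$ expected time and
$O(n\log\sigma)$ bits, with the exact length of the longest repeat reported
after each letter (Theorem~\ref{thm:main}). The time and space bounds
of~\cite{Be14} therefore hold online as well. Both are optimal up to
constant factors, since the algorithm reads the text and the tree determines
it.

The result has limits. Our time bound is amortized and expected, whereas
those of~\cite{BGKK26} are worst case, and we do not reach the
entropy-bounded space of~\cite{PR20}. Our tree offers neither lexicographic
ranks nor lowest common ancestors. The string depth of an arbitrary node
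takes $O(\log_\sigma n)$ time, against $O(\log^\epsilon n)$ in static trees.
We do not improve the offline bounds.

\section{Organization and overview of the techniques}
We run Weiner's algorithm itself, on a representation in which pointers are
short and most string depths are absent.

Pointers can be short because the tree has small separators even when its
suffix links are included. If we cut $k$ tree edges, only $O(\sigma k)$ pairs
of the resulting parts are joined by links. A part can thus keep one table of
its neighbors and refer to them by short indices, and no global rank is ever
needed. Using separators to shorten pointers goes back
to~\cite{BBK03,BB08}, and cutting dynamic trees into small encoded pieces
to~\cite{MRS01}. Nishimoto et al.~\cite{NKT22} avoid rank in a related way,
by pointers between intervals of the run-length Burrows-Wheeler transform.

The only old string depths that Weiner's algorithm needs, apart from the last
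one it reported, are those of maximal repeats. Belazzougui and
Cunial~\cite{BC19} showed that in a static tree these fit in $O(n)$ bits.
Online, however, a node can become a maximal repeat long after its depth has
been discarded. We recover such depths in constant amortized time. Every node
keeps a random number of low-order bits of its depth, $O(1)$ on average.
Following suffix links then reveals $2j$ bits of any depth in $O(2^j)$
expected steps, and a bisection asks for many bits only where edges are long.
This refines the sampling of whole depths along suffix links used
in~\cite{RNO11}.

Section~\ref{sec:prel} fixes the notation and the operations we need.
Section~\ref{sec:algo} gives the algorithm in terms of these operations.
Section~\ref{sec:large} implements them in $O(n(\log\sigma+\log\log n))$
bits, and Section~\ref{sec:small} removes the $\log\log n$ term.
Section~\ref{sec:appl} gives applications.

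\section{Background and preliminaries}
\label{sec:prel}
We work on a RAM with words of $\Theta(\log n)$ bits, multiplication and
random bits. The alphabet is $[1..\sigma]$ with $2\le\sigma\le n$. The current
text $X$ starts as a single end marker $\$$ and grows by \emph{prepending}
letters until its length is $n$. A text arriving from left to right is
handled by building the tree of its reverse. The input does not depend on our
random choices. We assume until Section~\ref{sec:complete} that $n$ is known.

\subsection{Suffix trees and Weiner links}
We identify each node of the suffix tree of $X$ with the string it spells.
The root is the empty string and the leaves are the suffixes. The other nodes
are the substrings that are followed in $X$ by at least two different
letters. There are at most $2n$ nodes. The \emph{depth} of $v$ is $|v|$, and
its \emph{level} is the number of its proper ancestors. The \emph{edge
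letter} of $v$ is the first letter on the edge from its parent. When children
are sorted by edge letter, preorder is lexicographic order.

Let $A(v)$ be the set of $a\in[1..\sigma]$ such that $av$ occurs in $X$. For
$a\in A(v)$ we call $(v,a)$ a \emph{link}.
\begin{itemize}
\item The link is \emph{explicit} if $av$ is a node. Then $v$ is the
\emph{suffix link} of $av$. Every node except the root and $\$$ has a suffix
link.
\item Otherwise the link is \emph{implicit}. All occurrences of $av$ are then
followed by the same letter, the \emph{direction} of the link.
\end{itemize}
The links are transitions of the suffix automaton of the reversed text, so
there are at most $3n$ of them~\cite{Bl85}. The set $A(v)$ can only grow as
$v$ moves towards the root. It is nonempty unless $v$ is the leaf $X$ or the
root.

Call $v$ \emph{maximal} if it is the root or $|A(v)|\ge2$. The parent of a
maximal node is maximal. Each position on an edge entering a maximal node
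spells a different nonempty string that is preceded by two different letters.
The reverse of that string is an internal node of the suffix tree of the
reversed text, and there are at most $n$ such nodes. This gives the following
bound.

\begin{lemma}\label{lem:max}
The edges entering maximal nodes have total length at most $n$.
\end{lemma}

\subsection{Compact dictionaries}
We use one data structure from the literature.

\begin{lemma}[Blandford and Blelloch~\cite{BB08}]\label{lem:dict}
A dictionary of $K$ pairs (key, data), each a bit string that fits in a word,
can be stored in $O(M+3K-K\log K)$ bits, where $M$ is the total length of all
keys and data. Lookups take constant time. Insertions and deletions take
constant expected amortized time.
\end{lemma}

Strings of $O(1)$ words are covered by simulating a larger word. In
particular, $K$ entries with keys of $\log n+O(\kappa)$ bits, for any
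$\kappa\ge1$, take $O(n+K\kappa)$ bits plus a constant times the length of
their data.

\subsection{Operations}
\label{sec:ops}
Each node carries a \emph{stamp}, defined in Section~\ref{sec:depth}. Some
nodes are \emph{marked}, and these also carry their depth. A node is accessed
through a \emph{handle} of $O(\log n)$ bits. The \emph{queries} are:
\begin{itemize}
\item the parent, edge letter, suffix link and stamp of a node, whether it is
marked, and its depth if it is;
\item the child with a given edge letter;
\item whether $(v,a)$ is a link, with $av$ if it is explicit and its
direction if it is implicit;
\item one step in an enumeration of the children of $v$, or of $A(v)$.
\end{itemize}
The \emph{updates} are:
\begin{itemize}
\item[U1.] add an implicit link;
\item[U2.] add an explicit link, or make an implicit link explicit;
\item[U3.] attach a new leaf;
\item[U4.] insert a node on the edge entering a node $u$, marking it with a
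given depth if $u$ is marked;
\item[U5.] mark, with a given depth, a node whose parent is marked.
\end{itemize}
Updates U1--U4 may change handles. The algorithm holds only $O(1)$ handles
when it performs them, and the representation corrects those. Update U5
changes no handle.

\section{Construction without stored depths}
\label{sec:algo}
Between letters we maintain the suffix tree of $X$ with all its links, and
the marked nodes are exactly the maximal ones. We also keep a handle to the
leaf $X$ and the depth $D$ of its parent.

\subsection{Inserting a suffix}
\label{sec:insert}
For a link $(y,a)$, let $\mathtt{target}(y,a)$ be the highest node that has
$ay$ as a prefix. If the link is explicit, this is $ay$. Otherwise we climb
from $y$ to its lowest ancestor $y'$ for which $(y',a)$ is explicit. Let $e$
be the edge letter of the child of $y'$ from which we arrived. The target is
the child of $ay'$ with edge letter $e$. If there is no such $y'$, it is the
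child of the root with edge letter $a$.

This is correct because every non-root node that is a prefix of $ay$ has the
form $av$, where $v$ is $y$ or an ancestor of $y$. For the same reason,
\begin{equation}\label{eq:level}
\text{if the climb ends at level $h$, the target has level at most $h+2$.}
\end{equation}

Now let a letter $a$ arrive, and let $v_0=X,v_1,v_2,\dots$ be the path from
the newest leaf to the root. We want the length $\ell$ of the longest prefix
of $aX$ that occurs in $X$. Suppose that $a$ occurs in $X$, and let $y$ be the
longest prefix of $X$ such that $ay$ occurs in $X$. That occurrence of $y$ is
followed by a letter different from the one that follows $y$ at the start of
$X$. So $y$ is a node. It is the first node on the path with $a\in A(y)$, and
$\ell=|y|+1$.

The depth of $y$ is available. If $y=v_1$, it is $D$. Otherwise $A(v_1)$ is
nonempty and does not contain $a$, while $A(y)\supseteq A(v_1)\cup\{a\}$. So
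$y$ is marked. The insertion proceeds as follows.
\begin{enumerate}
\item Climb to $y$ and report $\ell=|y|+1$. If there is no $y$, report
$\ell=0$.
\item If $y$ exists, compute $u=\mathtt{target}(y,a)$. If $(y,a)$ is
implicit, let $c$ be its direction.
\item For every $v_j$ with $j\ge1$ that lies strictly below $y$, add the
implicit link $(v_j,a)$, with the edge letter of $v_{j-1}$ as its direction.
If there is no $y$, do this up to and including the root.
\item Mark the nodes that have just become maximal
(Section~\ref{sec:depth}).
\item If $(y,a)$ is implicit, insert the node $ay$ on the edge entering $u$.
It takes over the edge letter of $u$, and $u$ gets edge letter $c$. Make
$(y,a)$ explicit.
\item Attach the leaf $aX$ below $ay$. Its edge letter is the letter that
follows $y$ at the start of $X$, which was seen in step~1. If there is no $y$,
attach it to the root with edge letter $a$. Add the explicit link $(X,a)$ and
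set $D=\ell$.
\item If step 5 created $ay$, add for every $b\in A(u)$ the implicit link
$(ay,b)$ with direction $c$.
\end{enumerate}

The only new nodes are $aX$ and possibly $ay$. For an old node $v$, the string
$av$ occurs for the first time exactly when $v$ is $v_0$ or is handled in
step~3. Its only occurrence is then at the start of $aX$, which gives the
stated direction. The only old implicit link that acquires a second
continuation is $(y,a)$.

If $ay$ is a new node, its occurrence at the start of $aX$ has no preceding
letter. Its other occurrences are those of $u$, and they all continue with
$c$. This justifies step~7, and shows that $ay$ is maximal exactly when $u$
is. The invariant is therefore preserved.

By~\eqref{eq:level}, the level of the new leaf is at most three more than the
level at which the climb ended. So all climbs together take $O(n)$ steps.
Step~7 takes $O(n)$ steps in total, because links are never removed. It
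remains to carry out step~4.

\subsection{Recovering string depths}
\label{sec:depth}
Let $R=\lceil\log\log_\sigma n\rceil$. When a node $v$ is created, it draws an
independent \emph{grade} $\rho\in[0..R]$ with $\Pr[\rho\ge j]=2^{-j}$.
\begin{itemize}
\item If $\rho<R$, its stamp consists of $\rho$ and $|v|\bmod4^\rho$.
\item If $\rho=R$, its stamp is \emph{full}. It consists of $|v|$ and the
length of the suffix whose insertion created $v$. That suffix has $v$ as a
prefix.
\end{itemize}
These values are known at creation, since $|v|$ is $\ell$ or $|aX|$. The root
and $\$$ receive full stamps.

To learn $|v|\bmod4^j$, follow suffix links from $v$ until reaching a node of
grade at least $\min(j,R)$. Add the number of steps to the value in its stamp.
The nodes on the way are distinct and have independent grades, so we obtain
the following.

\begin{lemma}\label{lem:probe}
For any node $v$, we can compute $|v|\bmod4^j$ in $O(2^j)$ expected time and
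operations, and $|v|$ itself in $O(2^R)=O(\log_\sigma n)$.
\end{lemma}

The next lemma is what makes the depths affordable. Its cost is proportional
to the string length of a path, which Lemma~\ref{lem:max} controls.

\begin{lemma}\label{lem:path}
Suppose we hold handles to all nodes on a downward path and know the depths
of its two ends, which differ by $x$. Then we can find the depths of all its
nodes in $O(x)$ expected time and operations.
\end{lemma}

Take the middle node of the path and the least $j$ with $4^j>x$. The depth of
this node lies between those of the ends, so it is determined by its residue
modulo $4^j$. By Lemma~\ref{lem:probe} this costs $O(\sqrt x)$. Then recurse
on the two halves.

Let the path have $e\le x$ edges. Round $k$ of the recursion has work to do
only if $2^k<e$. It treats at most $2^k$ subpaths, whose string lengths sum to
at most $x$. By the Cauchy-Schwarz inequality the round costs
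$O(\sqrt{2^kx})$. The sum over all rounds is $O(\sqrt{ex})=O(x)$. The nodes
and moduli that we ask about depend only on the text, so the expectations of
Lemma~\ref{lem:probe} apply. This proves Lemma~\ref{lem:path}.

We return to step~4. There is work to do only if $v_1$ is unmarked and
received a link in step~3. Let $v_m$ be the lowest marked node on the path.
Before step~3, the nodes $v_1,\dots,v_{m-1}$ all had the same one-letter set
$A(\cdot)$, and that letter was not $a$. They are thus exactly the nodes that
have become maximal. We know $|v_m|$ and $|v_1|=D$.

We keep a handle to $v_{m-1}$ from the climb, and descend from it along the
directions written in step~3. To save memory we treat the path from $v_m$ to
$v_1$ in segments of $2^R$ edges, from the top. The depth of the upper end of
a segment is known. That of the lower end is $D$ for the last segment. For the
other segments it is found by Lemma~\ref{lem:probe}, at constant expected cost
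per edge. We apply Lemma~\ref{lem:path} to the segment and mark its nodes from
top to bottom.

The expected cost is $O(D-|v_m|)$. The edges between $v_m$ and $v_1$ did not
enter maximal nodes before, and they do so from now on, even if they are later
subdivided. By Lemma~\ref{lem:max}, the expected cost over the whole
construction is $O(n)$.

Finally we bound the size of the stamps. Charge $\rho+1$ to a stamp that is
not full, and $\log n$ to a full one. The expected charge is
$O(1+2^{-R}\log n)=O(\log\sigma)$. By Hoeffding's inequality, the total
exceeds a suitable budget $O(n\log\sigma)$ with probability
$e^{-\Omega(n/\log^2n)}$. If this ever happens, all later nodes get grade $0$.
The answers stay correct and the time stays polynomial, so the expected time
is unaffected. (If $R=0$, the budget is never exceeded.) We have shown the
following.

\begin{lemma}\label{lem:algo}
The suffix tree can be built online, with $\ell$ reported after each letter,
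using $O(n)$ expected time and operations of Section~\ref{sec:ops}, and
$O(\log^2n)$ further bits. The total charge of the stamps is always
$O(n\log\sigma)$.
\end{lemma}

\section{Construction in $O(n(\log\sigma+\log\log n))$ bits}
\label{sec:large}
\subsection{Cutting the tree}
The \emph{weight} of a node $v$ is $1+|A(v)|$ plus its number of children. It
is at most $2\sigma+2$, and the total weight is $O(n)$.

Fix a limit $W\ge8(\sigma+1)$. We maintain a set of \emph{cut} edges, and call
the remaining connected components \emph{parts}. A new leaf joins the part of
its parent. A node inserted above $u$ joins the part of $u$. Neither action
changes the number of cut edges, and each update adds at most $2$ to the
weight of one part.

When a part becomes heavier than $W$, we \emph{split} it. We find a node whose
removal leaves components of at most half the weight, and cut its at most
$\sigma+2$ edges. Every resulting part has weight at most $3W/4$.

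Consider the sum, over all parts, of the weight in excess of $3W/4$. An update
raises this sum by at most $2$, and a split lowers it by at least $W/4$.
Cutting further edges cannot raise it.

\begin{lemma}\label{lem:cut}
There are $O(n/W)$ splits, and they cut $O(\sigma n/W)$ edges in total.
\end{lemma}

We now count the connections between parts. Suppose that $k$ edges are cut,
and list the nodes in lexicographic order. The nodes below a cut edge form an
interval of this list. The ends of these $k$ intervals divide the list into at
most $2k+1$ \emph{stretches}. All nodes of a stretch lie below the same cut
edges, and so belong to the same part.

A \emph{bundle} is a maximal set of explicit links that share their letter,
the stretch of their source and the stretch of their target. For a fixed
letter $a$, the map $v\mapsto av$ preserves lexicographic order. As we go
through the explicit links with letter $a$ in that order, the source stretch
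advances at most $2k$ times, and so does the target stretch.

\begin{lemma}\label{lem:bundle}
With $k$ cut edges there are at most $\sigma(4k+1)$ bundles. Each is an
interval in the sorted list of explicit links with its letter. In particular,
only $O(\sigma k+1)$ pairs of parts are joined by an edge or an explicit link.
\end{lemma}

The lexicographic order is used only in this argument. The data structure of
this section does not need to know it.

\subsection{Short pointers}
\label{sec:short}
Let $S=((\sigma+1)\lceil\log n\rceil)^2$ and
$\kappa=\log S=O(\log\sigma+\log\log n)$. We call the parts for the limit
$W=S$ \emph{blocks}, and number them consecutively. The \emph{name} of a node
is the pair formed by its block number and its slot in the block. Slots are
given out consecutively, so a name has $\log n+O(\kappa)$ bits. Names serve as
handles.

We view a number $d\le n$ as the pair $(\lfloor d/S\rfloor,d\bmod S)$. Names
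and numbers are thus both pairs, made of a \emph{high part} and an
$O(\kappa)$-bit low part.

A block stores $O(S)$ names and numbers, and keeps a \emph{table} of their
distinct high parts. Each entry has a reference count, and is deleted when the
count reaches zero. It also has an index, taken from a range of size $O(S)$
that is at least twice as large as the table can become. A new entry draws
random indices until it finds an unused one. Two global dictionaries map
(block, high part) to the index and count, and (block, index) to the high
part.

The \emph{short form} of a name or number replaces its high part by that
index. It has $O(\kappa)$ bits, and conversion in either direction takes
constant time. The tables have three kinds of entries.
\begin{enumerate}
\item \emph{Block numbers.} By Lemmas~\ref{lem:cut} and~\ref{lem:bundle},
there are $O(\sigma^2n/S+1)=O(n/\log^2n)$ of these.
\item \emph{High parts of depths of marked nodes.} The marked nodes of a block
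form a connected subtree. If its edges have total length $\lambda$, their
depths have at most $\lambda/S+2$ different high parts. By
Lemmas~\ref{lem:max} and~\ref{lem:cut}, the total is
$O(\sigma n/S+1)=O(n/\log^2n)$.
\item \emph{High parts from full stamps.} By Lemma~\ref{lem:algo}, there are
$O(n/\log_\sigma n)$ of these.
\end{enumerate}
At $O(\log n)$ bits per entry, all tables take $O(n\log\sigma)$ bits. So do
the counters that hold the weight and next free slot of each block.

The tree itself is kept in three dictionaries. All names and all large numbers
in their data are in short form.
\begin{itemize}
\item Under the name of $v$ we store its parent, its edge letter, its first
letter, its suffix link, its stamp, its mark and its depth if it is marked. We
also store the first entries of two linked lists of letters, one for its
children and one for $A(v)$.
\item Under (name of $v$, $c$) we store the child with edge letter $c$, and
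the next letter in the list of children.
\item Under (name of $v$, $a$) we store $av$ or the direction of the link, and
the next letter in $A(v)$.
\end{itemize}
There are $O(n)$ entries, with keys of $\log n+O(\kappa)$ bits and data of
$O(\kappa)$ bits. By Lemma~\ref{lem:dict} they take $O(n\kappa)$ bits. Apart
from splits, every query and update touches $O(1)$ entries.

To split a block, we traverse it, copy its entries in plain form, and delete
them. We find the node at which to cut, and reinsert the entries under new
names. One of the new blocks keeps the old number. Every pointer into the
block is the reverse of a pointer stored in the block: parent and child, or
explicit link and suffix link. So all of them can be found and corrected.

The weight counts children and links, so a split takes $O(S)$ dictionary
operations. By Lemma~\ref{lem:cut}, all splits take $O(n)$ expected time. The
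plain copy needs $O(S\log n)$ bits. This is $o(n)$ if $\sigma\le n^{1/4}$. For
larger $\sigma$ it is $O(n\log\sigma)$, since a split requires $S=O(n)$.

\begin{lemma}\label{lem:large}
The operations of Section~\ref{sec:ops} can be supported in
$O(n(\log\sigma+\log\log n))$ bits. Queries take constant time, and the
updates of the whole construction take $O(n)$ expected time.
\end{lemma}

\section{Construction in $O(n\log\sigma)$ bits}
\label{sec:small}
The space in Lemma~\ref{lem:large} is compact when $\sigma\ge\log^{1/10}n$. We
now assume that $\sigma<\log^{1/10}n$, so that $\kappa=O(\log\log n)$. We can
no longer afford a short pointer for every link, and will store one per
bundle.

\subsection{Encoding small clusters}
We keep the blocks and their tables, and maintain a second partition with
limit $s=\lceil\sqrt{\log n}\,\rceil$. Its parts are called \emph{clusters}.
Every edge cut for the blocks is also cut for the clusters, so each cluster
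lies inside one block. By Lemmas~\ref{lem:cut} and~\ref{lem:bundle}, the
clusters have $O(\sigma n/s)$ cut edges and $O(\sigma^2n/s)$ bundles.

Slots and names now belong to clusters instead of nodes. A handle consists of
a cluster name and a position in the preorder of that cluster, with children
sorted by edge letter. Under its name, a cluster stores a single \emph{code}.
The code lists the nodes in preorder and records the following, with all names
and all large numbers in short form.
\begin{enumerate}
\item For each node: its edge letter, its stamp and its mark; the edge letters
of its children, each with a bit saying whether that edge is cut; and the
letters of $A(v)$, each with its type and, if implicit, its direction.
\item For each cut edge incident to the cluster: the cluster at the other end.
\item For each explicit link $(v,a)$ with $v$ in the cluster: the cluster
containing $av$. This is abbreviated to one bit if it is the same as for the
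previous explicit link with letter $a$ in the code.
\item For each node $av$ of the cluster that has a suffix link: the letter $a$
and the cluster containing $v$. This pair is abbreviated to one bit if it is
the same as for the previous such node.
\item For each marked node: its depth, if it is the top node of the cluster or
its edge is longer than $S$. Otherwise, the length of its edge in Elias'
$\gamma$ code.
\end{enumerate}

We first bound the space. Item~1 takes $O(\log\sigma)$ bits per unit of
weight, plus a constant times the charge of the stamps. Item~2 takes
$O(\kappa)$ bits per cut edge.

By Lemma~\ref{lem:bundle}, the links of a bundle are consecutive in item~3.
Their targets are consecutive in item~4, because any node lying between two of
them starts with the same letter. So only the first member of a bundle can be
written out in either item. Items 2--4 therefore take
$O(n+\kappa\sigma^2n/s)=O(n)$ bits in total.

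Item~5 takes $O(\kappa)$ bits per cluster, and $O(1+\log x)$ bits for any
other marked node whose edge has length $x$. By Lemma~\ref{lem:max} this is
$O(n)$ bits. The keys of the dictionary add $O(n+\kappa\sigma n/s)=O(n)$ bits.

The block tables obey the same bounds as before. Their reference counts
include every stored name and number, whether or not it is abbreviated. The
total space is thus $O(n\log\sigma)$ bits.

\subsection{Operating on the codes}
Even without abbreviations, a code has only $O(s\kappa)=o(\log n)$ bits.
Consider any of our functions of one code and $O(\kappa)$ further bits. It can
be tabulated in $n^{o(1)}$ time and space before the first letter arrives. So
we can read or change any field of a code in constant time, and restore the
abbreviations as we do so.

Most queries read one code and translate one short form. Three need a little
more.
\begin{itemize}
\item \emph{Parent of the top node of a cluster $\mu$.} Item~2 gives the
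parent cluster $\mu'$. We compute the short form of $\mu$ in the block of
$\mu'$. Exactly one child edge in the code of $\mu'$ carries it.
\item \emph{Explicit links and suffix links.} The explicit links with letter
$a$ from $\mu$ to $\mu'$ preserve preorder. Hence the $i$th of them in the code
of $\mu$ ends at the $i$th node of $\mu'$ for which item~4 records $(a,\mu)$.
One lookup in each code follows the link, in either direction.
\item \emph{Depth of a marked node.} One lookup finds its nearest ancestor in
the cluster, possibly itself, whose depth is written out. The same lookup sums
the edge lengths in between.
\end{itemize}

Update U2 rewrites the codes at the two ends of the link. Every other update
rewrites one code. In particular, if U4 subdivides a cut edge, the code above
that edge still names the right cluster. The edge lengths needed by U4 and U5
are differences between the given depth and depths of marked neighbors.
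Inserting a node shifts the later preorder positions of its cluster by one,
and the handles held by the algorithm are shifted accordingly.

To split a cluster, we first resolve its $O(s)$ cut edges, explicit links and
suffix links into plain handles. We then cut it and write the new codes, in
$O(s)$ time. Finally we overwrite the cluster name recorded at the far end of
each of these pointers. Preorder positions in other clusters do not change, so
each correction takes constant expected amortized time.

A block is split in the same way, by decoding all its clusters, in $O(S)$
time. By Lemma~\ref{lem:cut}, both kinds of split take $O(n)$ expected time in
total.

\begin{lemma}\label{lem:small}
For $\sigma<\log^{1/10}n$, the bounds of Lemma~\ref{lem:large} hold with
$O(n\log\sigma)$ bits of space.
\end{lemma}

\subsection{Completing the construction}
\label{sec:complete}
The stamps also locate an occurrence of any node $v$. We descend from $v$,
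always to the first child in the enumeration, until we meet a full stamp or a
leaf. This takes $O(\log_\sigma n)$ expected steps. A full stamp names a suffix
that starts with $v$. A leaf is such a suffix, and Lemma~\ref{lem:probe} gives
its length.

Combining Lemmas~\ref{lem:algo}, \ref{lem:large} and~\ref{lem:small} gives the
main result.

\begin{theorem}\label{thm:main}
Let a text of length $n$ over an alphabet of size $\sigma\le n$ arrive one
letter at a time, from right to left. Its suffix tree can be maintained in
$O(n)$ expected total time and $O(n\log\sigma)$ bits. After each letter, and
before the next is read, the algorithm reports the exact length of the longest
prefix that occurs twice in the current text.

Between letters, the tree supports parent, child, suffix link and explicit
Weiner link queries in constant time. It returns the string depth of any node,
and a position where that node occurs, in $O(\log_\sigma n)$ expected time.
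\end{theorem}

If $n$ is unknown, we start with capacity $\sigma$ and also store the text.
Whenever the capacity is reached, we double it and rebuild. This changes the
bounds by a constant factor.

\section{Applications}
\label{sec:appl}
In this section the text $T$ arrives from left to right, and we apply
Theorem~\ref{thm:main} to its reverse. The value $\ell_i$ reported for the
$i$th letter is then the length of the longest repeating suffix of $T[1..i]$.
This letter creates exactly $i-\ell_i$ new distinct substrings, so their
number can be maintained as well.

In the Lempel-Ziv parsing, each phrase is either a new letter or the longest
prefix of the unparsed text that also starts at an earlier position. The best
online bound we know in compact space is $O(n\log n)$ time~\cite{YIBIT14}.

Suppose that the current phrase has $f$ letters. The next letter extends it
exactly when the reported length is at least $f+1$. Step~1 of
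Section~\ref{sec:insert} decides this before the tree is changed. If a copied
phrase ends, we take a child of $v_1$ other than the leaf $X$ and locate an
occurrence of it. This gives an earlier occurrence of the previous longest
repeating suffix, and hence a source for the phrase. There are
$O(n/\log_\sigma n)$ phrases~\cite{LZ76}, so all sources are found in $O(n)$
expected time.

A pattern can be matched against the current text at any moment. We keep the
length of the current match, and the highest node $v$ that has the reversed
match as a prefix. On reading a pattern letter $a$, we climb from $v$ to the
first node $y$ with $a\in A(y)$ and move to $\mathtt{target}(y,a)$. If there is
no such $y$, we restart at the root with length zero.

If $y=v$, the length grows by one. Otherwise it becomes $|y|+1$. As in
Section~\ref{sec:insert}, $y$ is then marked or is the parent of the newest
leaf, so $|y|$ is available. By~\eqref{eq:level}, a pattern of length $m$ takes
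$O(m)$ time. If the whole pattern matches, we traverse the subtree of the final
node and apply Lemma~\ref{lem:probe} to each leaf.

\begin{theorem}
The longest repeating suffix array, the number of distinct substrings and the
Lempel-Ziv parsing of a text can all be computed online in $O(n)$ expected
time and $O(n\log\sigma)$ bits. At any moment, the matching statistics of a
pattern of length $m$ against the text read so far can be computed in $O(m)$
time. Its $\mathit{occ}$ occurrences can be reported in
$O(m+\mathit{occ}\cdot\log_\sigma n)$ expected time.
\end{theorem}

\end{document}
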